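\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title{Amenable groups in nil and algebraic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16N40, 16U60, 16P90, 20F45, 20F50, 43A07}
\keywords{Kurosh problem, nil algebras, algebraic algebras, Golod groups,
unipotent groups, adjoint group, amenability, growth, Tits alternative}

\begin{abstract}
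The Grigorchuk group is a finitely generated amenable group that is not
nilpotent and consists of unipotent elements of an algebra of characteristic~$2$.
We prove that characteristic zero admits no such group: a group generated by
finitely many unipotent elements of an arbitrary associative algebra of
characteristic zero is either nilpotent or non-amenable.
No grading, growth condition, or identity is assumed.
Over any field, an amenable group of algebraic elements is
(locally nilpotent)-by-abelian-by-periodic.

We also solve the Kurosh problem positively under an amenability assumption.
A nil ring is locally nilpotent if and only if its adjoint group is amenable,
and an algebraic algebra with an amenable group of units is locally finite
dimensional, the field being arbitrary.
In particular, all Golod groups of characteristic zero are non-amenable,
including those that come from nil algebras of Gelfand--Kirillov dimension two.
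The proofs rest on an isoperimetric inequality valid in every infinite
dimensional algebra generated by finitely many finite dimensional subalgebras.
\end{abstract}
\maketitle

Section~\ref{Sintro} reviews earlier work, and Section~\ref{Sdef} fixes
terminology and quotes the classical theorems that we use.
The results are listed in Section~\ref{Smain}.
The basic inequality is proved in Section~\ref{Sineq},
and the remaining sections derive its consequences.

\section{Introduction: Nil algebras and their groups}\label{Sintro}

\subsection{The Kurosh problem and Golod groups}
Kurosh asked whether a finitely generated algebraic algebra must have finite
dimension. Golod~\cite{Golod} found, over every field, an infinite dimensional
nil algebra with finitely many generators $x_1,\dots,x_r$.
Given any such algebra, we call $\langle 1+x_1,\dots,1+x_r\rangle$ its
\emph{Golod group}. In characteristic $p$ it is an infinite $p$-group.
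In characteristic zero it is a torsion-free group of unipotent elements.

The algebras of Golod grow exponentially, but much smaller ones are now known.
Lenagan and Smoktunowicz~\cite{LenSmo} obtained polynomial growth over countable
fields. Zheng~\cite{Zheng} reached Gelfand--Kirillov dimension two over all
fields, which is the least possible value; see also Gubarev~\cite{Gubarev}.
One may hope that such small algebras produce small groups.

\subsection{Analogues of the Grigorchuk group}
The model of a small infinite periodic group is the Grigorchuk group.
It has intermediate growth~\cite{Grig} and is therefore amenable.
The Gupta--Sidki $p$-groups~\cite{GuSi} are amenable as well~\cite{BKN}.
Restricted Lie algebras with similar features were found by
Petrogradsky~\cite{Pe06} and by Shestakov and Zelmanov~\cite{ShZe}.
Petrogradsky and Shestakov~\cite{PeSh} built fractal Lie, associative, Poisson,
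and Jordan superalgebras of polynomial growth. They point to associative nil
algebras, and to the periodic groups that these would yield, as the
analogues one would most like to have.

\subsection{Characteristic zero}
The known reason to believe that characteristic zero is different is the
following result.

\begin{Theorem}[Martinez and Zelmanov~\cite{MaZe}]\label{TMZ}
Let a Lie algebra of characteristic zero be graded by an abelian group so that
the dimensions of the components are bounded and all homogeneous elements are
$\ad$-nilpotent. Then it is locally nilpotent.
\end{Theorem}

The bound on dimensions cannot be dropped, because of the nil algebras above.
It is also a condition on the Lie algebra and not on the size of a group.
So Theorem~\ref{TMZ} leaves open whether characteristic zero admits a finitely
generated unipotent group that is amenable, or even of intermediate growth,
without being nilpotent.

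\subsection{Amenability}
For groups of matrices, amenability is governed by the Tits
alternative~\cite{Tits}, whose proof produces free subgroups.
This approach is not available for nil algebras, since in characteristic $p$
their groups are periodic.
Non-amenable groups without free subgroups were first constructed by
Olshanskii~\cite{Olsh}.
The result closest to ours is the theorem of Ershov~\cite{Ershov} that
Golod--Shafarevich groups have infinite quotients with property~(T),
and hence are non-amenable.
It needs a presentation with few relations, and no such presentation is
available for the groups of a general nil algebra.
Below we show that infinite dimensionality alone is enough.

\section{Basic definitions: algebraic elements, amenability}\label{Sdef}

\subsection{Algebras and their groups}
The ground field is $K$. Unless stated otherwise, algebras are associative.
For an algebra $A$ with unit, $A^\times$ is its group of units and
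$\Rad A$ its Jacobson radical.
For $X\subset A$ we write $\langle X\rangle_K$ for the linear span and
$\Alg(X)$ for the subalgebra without unit generated by $X$.
The span of a subgroup of $A^\times$ is a subalgebra.

An element $x$ is \emph{algebraic of degree $d$} if the unital subalgebra
$K[x]$ has dimension $d$. If such an element is invertible, then
$x^{-1}\in K[x]$. An element $g$ is \emph{unipotent} if $g-1$ is nilpotent.
An algebra is \emph{locally finite} if its finitely generated subalgebras have
finite dimension.

For a nil ring $R$, the set $1+R$ is a subgroup of the units of the unital hull
of $R$, called the \emph{adjoint group}. Subrings and factor rings of $R$ give
subgroups and factor groups of $1+R$.

Every ring has a largest locally nilpotent ideal, and the factor ring by it has
no nonzero locally nilpotent one-sided ideals. For algebraic algebras the same
holds with ``locally finite'' in place of ``locally nilpotent''
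\cite[Chapters VIII, X]{Jac}.

\subsection{Amenable groups}
By the criterion of F\o lner, a group $G$ is \emph{amenable} if and only if for
every finite $S\subset G$ and every $\varepsilon>0$ there is a nonempty finite
$F\subset G$ with $|SF\setminus F|\le\varepsilon|F|$.
Finite groups, abelian groups, and groups of subexponential growth are amenable,
while nonabelian free groups are not.
Amenability passes to subgroups, factor groups, extensions, and directed unions.
See~\cite{CSC} for these facts.

We need the Tits alternative combined with the Lie--Kolchin--Malcev theorem
\cite{Tits}, \cite[Theorem 3.6]{Wehr}.

\begin{Theorem}\label{TTits}
A finitely generated amenable subgroup of $\GL_n(K)$ has a subgroup of finite
index that is triangularizable over the algebraic closure $\bar K$.
\end{Theorem}

\section{Main results: amenability forces finite dimension}\label{Smain}

Let $A$ be an arbitrary algebra with unit. We prove the following.

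\begin{enumerate}
\item
Let $\ch K=0$ and let $G\le A^\times$ be generated by finitely many unipotent
elements. Then $G$ is either nilpotent or non-amenable (Theorem~\ref{Tzero}).
In particular, $G$ never has intermediate growth.
\item
More precisely, if the generators satisfy $(g_i-1)^{d_i}=0$ and
$\langle G\rangle_K$ is infinite dimensional, then
$$|F|\le\sum_{i}(d_i-1)\,|g_iF\setminus F|$$
for every finite $F\subset G$ (Theorem~\ref{Tisop}).
\item
Let $\ch K=p>\sum_i(d_i-1)$. Then a group with such generators is either
finite or non-amenable (Theorem~\ref{Tp}).
\item
Over any field, an amenable group of algebraic elements of $A$ is
(locally nilpotent)-by-abelian-by-periodic (Theorem~\ref{Tstructure}).
\item
A nil ring is locally nilpotent if and only if its adjoint group is amenable
(Theorem~\ref{Tnil}).
\item
Let $A$ be algebraic, the field being arbitrary. Then $A^\times$ is amenable if
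and only if $A$ is locally finite and either $K$ is algebraic over a finite
field or $A/\Rad A$ is commutative (Theorem~\ref{Talg}, Corollary~\ref{Calg}).
\item
Golod groups of characteristic zero are non-amenable.
For Lie and Jordan algebras there is an analogue of Theorem~\ref{TMZ} in which
amenability replaces both the grading and the bound on dimensions.
An amenable residually torsion-free nilpotent group generated by finitely many
bounded left Engel elements is nilpotent (Section~\ref{Sappl}).
\end{enumerate}

\begin{Remark}
In (i) only the generators have to be unipotent.
Statement (v) shows that every finitely generated infinite dimensional nil
algebra, self-similar or not, has a non-amenable adjoint group,
however slowly the algebra grows.
\end{Remark}

\begin{Remark}
Nothing can be said about the periodic factor in (iv) beyond its amenability,
because a periodic group consists of algebraic elements of its group algebra.
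Also, ``non-amenable'' cannot be replaced in (i) by ``contains a nonabelian free
subgroup'': Golod~\cite{Golod69} constructed three-generated infinite
dimensional algebras in which all two-generated subalgebras are nilpotent.
\end{Remark}

\section{An isoperimetric inequality}\label{Sineq}

In this section we prove the inequality on which the paper is based.
The idea is as follows. A finite set of units spans a finite dimensional space,
and this space cannot be invariant under an infinite dimensional subalgebra.
Hence some point of the set has few neighbours in some direction.
We delete such points one after another and count.
This way of counting is borrowed from the solution of the joints problem by
Quilodr\'an~\cite{Qui} and by Kaplan, Sharir, and Shustin~\cite{KSS}.

Let $G$ be a group. For $i=1,\dots,r$ fix an integer $m_i\ge0$ and a family
$T_i=(t_{i1},\dots,t_{iN_i})$ of elements of $G$, repetitions being allowed.
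For $E\subset G$ and $u\in G$ put
$$n_i(E,u)=|\{k\mid t_{ik}u\in E\}|.$$
We say that $w\in E$ is \emph{exposed in direction $i$} if
$n_i(E,t_{ik}^{-1}w)\le m_i$ for all $k$.
We write $T_i^{-1}F=\bigcup_k t_{ik}^{-1}F$.

\begin{Lemma}\label{Lcount}
Suppose that every nonempty finite subset of $G$ has an element exposed in some
direction. Then every finite $F\subset G$ satisfies
\begin{equation}\label{main}
|F|\le\sum_{i=1}^r\frac{m_i}{N_i}\,|T_i^{-1}F|.
\end{equation}
If moreover $\sum_i m_i/N_i<1$, then $G$ is non-amenable.
\end{Lemma}
\begin{proof}
Delete the elements of $F$ one at a time. At each step choose an element that is
exposed in the set remaining at that moment, and record one direction in which
it is exposed. Let $F_i$ be the set of elements with recorded direction $i$,
and put
$$P_i=\{(u,k)\mid u\in G,\ 1\le k\le N_i,\ t_{ik}u\in F_i\}.$$
Then $|P_i|=N_i|F_i|$, and the first coordinate of each pair lies in
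$T_i^{-1}F$.

Fix an element $u$ that occurs as a first coordinate. Among the points
$t_{ik}u$ with $(u,k)\in P_i$, let $w=t_{il}u$ be the one deleted first, and let
$E$ be the set from which it is deleted. All these points lie in $E$.
Since $w$ is exposed in $E$ in direction $i$, the number of such $k$ is at most
$n_i(E,u)=n_i(E,t_{il}^{-1}w)\le m_i$.
Thus $N_i|F_i|\le m_i|T_i^{-1}F|$. Summation over $i$ gives~\eqref{main}.

If $G$ is amenable, then for each $\varepsilon>0$ there is a nonempty finite $F$
with $|T_i^{-1}F|\le(1+\varepsilon)|F|$ for all $i$.
So~\eqref{main} gives $\sum_i m_i/N_i\ge1$.
\end{proof}

\begin{Theorem}\label{Tineq}
Let $G\le A^\times$. Let $B_1,\dots,B_r$ be finite dimensional unital
subalgebras of $A$ that generate an infinite dimensional subalgebra.
Suppose that $T_i$ is a family of $N_i$ elements of $G\cap B_i$ such that any
$m_i+1$ of its members with distinct indices span $B_i$.
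Then~\eqref{main} holds for all finite $F\subset G$.
In particular, $G$ is non-amenable if $\sum_i m_i/N_i<1$.
\end{Theorem}
\begin{proof}
We verify the hypothesis of Lemma~\ref{Lcount}.
Assume that a nonempty finite set $E\subset G$ has no exposed element,
and put $M=\langle E\rangle_K$.
Take $w\in E$ and a direction $i$. For some $k$, the element $u=t_{ik}^{-1}w$
satisfies $n_i(E,u)>m_i$. The members $t$ of $T_i$ with $tu\in E$ therefore
span $B_i$, so $B_iu\subset M$. Hence
$$B_iw=B_it_{ik}u\subset B_iu\subset M.$$
Thus $B_iM\subset M$ for all $i$, and $BM\subset M$ for the subalgebra $B$
generated by $B_1,\dots,B_r$. Any $w\in E$ is invertible, so
$\dim B=\dim Bw\le|E|$, a contradiction.
\end{proof}

Call a subset of a finite dimensional space \emph{ample} if it is not contained
in a finite union of proper subspaces. For example, a Zariski dense subgroup of
a connected linear algebraic group is ample in its linear span.

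\begin{Corollary}\label{Cample}
Let $G\le A^\times$ be amenable. Let $B_1,\dots,B_r$ be finite dimensional
unital subalgebras such that $G\cap B_i$ is ample in $B_i$ for each $i$.
Then $B_1,\dots,B_r$ generate a finite dimensional subalgebra.
\end{Corollary}
\begin{proof}
Put $d_i=\dim B_i$ and fix $N>\sum_i(d_i-1)$.
Choose $t_{i1},\dots,t_{iN}\in G\cap B_i$ successively, each outside all
subspaces spanned by at most $d_i-1$ of the preceding ones.
This is possible by ampleness. Any $d_i$ of these elements are linearly
independent and so span $B_i$.
Apply Theorem~\ref{Tineq} with $m_i=d_i-1$ and $N_i=N$.
\end{proof}

Resolvents provide explicit families.

\begin{Corollary}\label{Cresolvent}
Let $x_1,\dots,x_r\in A$ be algebraic of degrees $d_1,\dots,d_r$ and generate an
infinite dimensional subalgebra. Let $\Lambda\subset K$ be a finite set such
that $|\Lambda|>\sum_i(d_i-1)$ and all elements $1-\lambda x_i$,
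$\lambda\in\Lambda$, are invertible.
Then these elements generate a non-amenable group.
\end{Corollary}
\begin{proof}
Take $B_i=K[x_i]$, $T_i=((1-\lambda x_i)^{-1})_{\lambda\in\Lambda}$, and
$m_i=d_i-1$. It suffices to show that any $d_i$ members of $T_i$ are linearly
independent. Let $\sum_{\lambda\in\Lambda'}c_\lambda(1-\lambda x_i)^{-1}=0$,
where $|\Lambda'|=d_i$. The polynomial
$$\sum_{\lambda\in\Lambda'}c_\lambda
\prod_{\mu\in\Lambda'\setminus\{\lambda\}}(1-\mu t)$$
has degree less than $d_i$ and annihilates $x_i$, so it is zero.
The rational functions $(1-\lambda t)^{-1}$ are linearly independent,
hence all $c_\lambda$ vanish.
\end{proof}

\section{Unipotent groups and groups of algebraic elements}\label{Sunip}

In this section we apply Theorem~\ref{Tineq} to cyclic subgroups.
We begin with a statement that is valid over any field.

Call an algebraic unit $g$ \emph{stable} if $K[g^m]=K[g]$ for all $m\ge1$.

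\begin{Lemma}\label{Lstable}
Let $g\in A^\times$ be algebraic.
\begin{enumerate}
\item Some power $g^n$, $n\ge1$, is stable.
\item If $g$ is stable, then its powers form an ample subset of $K[g]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (i), choose $n$ with $\dim K[g^n]$ minimal.

For (ii), put $d=\dim K[g]$ and suppose that finitely many proper subspaces
cover all powers of $g$. By the theorem of van der Waerden on arithmetic
progressions, one of them contains $g^a,g^{a+m},\dots,g^{a+(d-1)m}$ for some $a$
and some $m\ge1$. These elements span $g^aK[g^m]=K[g]$, a contradiction.
\end{proof}

\begin{Lemma}\label{Ltriang}
Let an amenable group $H\le A^\times$ be generated by stable elements
$g_1,\dots,g_r$. Then the algebra $\langle H\rangle_K$ is finite dimensional and
embeds, with its unit, in an algebra of upper triangular matrices over $\bar K$.
\end{Lemma}
\begin{proof}
The algebra $\langle H\rangle_K$ is generated by the subalgebras $K[g_i]$.
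It is finite dimensional by Lemma~\ref{Lstable} and Corollary~\ref{Cample}.
Consider its regular representation. By Theorem~\ref{TTits}, a subgroup
$H_0\le H$ of finite index is triangular in some basis over $\bar K$.
Each $g_i$ has a power $g_i^m\in H_0$ with $m\ge1$, and
$g_i\in K[g_i^m]$. Hence $\langle H\rangle_K=\langle H_0\rangle_K$,
and this algebra is triangular.
\end{proof}

\begin{Theorem}\label{Tstructure}
Let $K$ be any field and let $G\le A^\times$ be an amenable group of algebraic
elements. Let $N$ be the subgroup generated by the stable elements of $G$. Then
\begin{enumerate}
\item $N$ is normal and $G/N$ is periodic;
\item the algebra $\langle N\rangle_K$ is locally finite;
\item the commutator subgroup $[N,N]$ is locally nilpotent and consists of
unipotent elements.
\end{enumerate}
\end{Theorem}
\begin{proof}
Conjugates of stable elements are stable, so (i) follows from
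Lemma~\ref{Lstable}. The group $N$ is the directed union of its subgroups $H$
generated by finitely many stable elements. Accordingly, $\langle N\rangle_K$ and
$[N,N]$ are the directed unions of the algebras $\langle H\rangle_K$ and the
groups $[H,H]$. By Lemma~\ref{Ltriang}, each $\langle H\rangle_K$ is finite
dimensional and each $[H,H]$ is unitriangular.
\end{proof}

Now let $(g-1)^d=0$, and let $\varphi$ be a nonzero linear function on $K[g]$.
For all $k\in\Z$ we have
\begin{equation}\label{binom}
\varphi(g^k)=\sum_{j=0}^{d-1}\binom kj\varphi\big((g-1)^j\big).
\end{equation}
Suppose that $\ch K=0$ or $\ch K\ge d$. Then the right hand side is a nonzero
polynomial in $k$ of degree less than $d$.
Hence any $d$ powers of $g$ whose exponents are distinct in $K$ span $K[g]$.
In particular, unipotent elements are stable in characteristic zero.

\begin{Theorem}\label{Tisop}
Let $\ch K=0$. Let $G\le A^\times$ be generated by $g_1,\dots,g_r$ with
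$(g_i-1)^{d_i}=0$, and suppose that $\dim\langle G\rangle_K=\infty$.
Then every finite $F\subset G$ satisfies
\begin{equation}\label{isop}
|F|\le\sum_{i=1}^r(d_i-1)\,|g_iF\setminus F|.
\end{equation}
\end{Theorem}
\begin{proof}
Apply Theorem~\ref{Tineq} with $B_i=K[g_i]$, $T_i=(g_i^{-k})_{0\le k<N}$, and
$m_i=d_i-1$. Since $|g_i^{k+1}F\setminus g_i^kF|=|g_iF\setminus F|$, we have
$|T_i^{-1}F|\le|F|+N|g_iF\setminus F|$. Thus~\eqref{main} gives
$$|F|\le\sum_{i=1}^r(d_i-1)\Big(\frac{|F|}N+|g_iF\setminus F|\Big).$$
Let $N\to\infty$.
\end{proof}

Taking balls for $F$, we see that the ball of radius $n$ in $G$ has at least
$(1+1/D)^n$ elements, where $D=\sum_i(d_i-1)$.

\begin{Theorem}\label{Tzero}
Let $\ch K=0$ and let $G\le A^\times$ be generated by unipotent elements
$g_1,\dots,g_r$. The following conditions are equivalent:
\begin{enumerate}
\item $G$ is amenable;
\item $G$ has subexponential growth;
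\item $G$ is nilpotent;
\item the algebra $\Alg(g_1-1,\dots,g_r-1)$ is nilpotent.
\end{enumerate}
\end{Theorem}
\begin{proof}
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii)$\Rightarrow$(i) are
standard. Assume (i). The generators are stable, so Lemma~\ref{Ltriang} embeds
$\langle G\rangle_K$ in an algebra of upper triangular matrices.
The nilpotent elements $g_i-1$ become strictly upper triangular,
and (iv) follows.
\end{proof}

\begin{Theorem}\label{Tp}
Let $\ch K=p>0$. Let $G\le A^\times$ be generated by $g_1,\dots,g_r$ with
$(g_i-1)^{d_i}=0$, where $\sum_i(d_i-1)<p$.
Then $G$ is either finite or non-amenable.
\end{Theorem}
\begin{proof}
We regard $A$ as an algebra over $\F_p$. If $G$ is infinite, then the
subalgebras $B_i=\F_p[g_i]$ generate an infinite dimensional algebra.
Since $d_i\le p$, formula~\eqref{binom} allows us to apply Theorem~\ref{Tineq}
with $T_i=(g_i^k)_{0\le k<p}$ and $m_i=d_i-1$.
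\end{proof}

\begin{Remark}
Consider $g_1=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
$g_2=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ over $K[t]$.
In characteristic zero, the right hand side of~\eqref{isop} equals $|F|+1$ for
$F=\{1,g_2,\dots,g_2^n\}$, so~\eqref{isop} is asymptotically sharp.
In characteristic~$2$ these matrices generate the infinite dihedral group,
so the bound in Theorem~\ref{Tp} is sharp for $p=2$.
For odd $p$, the Gupta--Sidki group inside its group algebra has $r=2$ and
$d_1=d_2=p$. Hence the bound is always within a factor of two of the best one.
\end{Remark}

\section{Adjoint groups of nil rings}\label{Snil}

Over $\F_2$, a hyperplane contains half of the space, and the conditions of
Theorem~\ref{Tineq} are too restrictive. In this section we get around this by
producing subspaces of codimension two.
For that we use a degree function that can always be increased.
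It is an algebraic counterpart of the extremal norms known from the theory of
the joint spectral radius~\cite{Bar}.

\begin{Lemma}\label{Ldegree}
Let $A$ be an infinite dimensional unital algebra generated by a finite set $Z$.
There is a function $\delta\colon A\to\Z\cup\{-\infty\}$ such that
\begin{enumerate}
\item $\delta(0)=-\infty$, and $\{v\mid\delta(v)\le n\}$ is a subspace for each
$n\in\Z$;
\item $\max_{z\in Z}\delta(zw)=\delta(w)+1$ for all $w\in A$;
\item $\delta(w)\ne-\infty$ for all $w\in A^\times$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $A_n$ be the span of the words of length at most $n$ in $Z$.
For $w\ne0$ let $\deg w$ be the least $n$ with $w\in A_n$,
and let $\deg0=-\infty$. Put
$$f_k(w)=\max_{z_1,\dots,z_k\in Z}\deg(z_k\cdots z_1w)-k .$$
We have $f_{k+1}(w)\le f_k(w)$, so we may define $\delta(w)=\lim_k f_k(w)$.
Each $f_k$ has property (i), hence so does $\delta$.
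The equality $\max_{z}f_k(zw)=f_{k+1}(w)+1$ gives (ii).

Since $A$ is infinite dimensional, $A_k\ne A_{k-1}$ for all $k\ge1$.
Thus $f_k(1)=0$ for all $k$, and $\delta(1)=0$.
If $w^{-1}\in A_n$, then (i) and (ii) give
$0=\delta(w^{-1}w)\le\delta(w)+n$. This proves (iii).
\end{proof}

\begin{Lemma}\label{Lpair}
Let $X$ and $Y$ be finite subsets of a unital algebra over an arbitrary field.
Suppose that $xx'=yy'=0$ for all $x,x'\in X$ and $y,y'\in Y$, and that
$\Alg(X\cup Y)$ is infinite dimensional.
Put $S_1=X\cup XYX$ and $S_2=Y\cup YXY$.
Then the elements $1+s$, $s\in S_1\cup S_2$, generate a non-amenable group $G$.
\end{Lemma}
\begin{proof}
We may assume that the algebra is generated by $Z=X\cup Y$.
Let $\delta$ be the function of Lemma~\ref{Ldegree}.
The product of any two elements of $S_i$ is zero. Hence the elements
$$t_\varepsilon=1+\sum_{s\in S_i}\varepsilon_s s,\qquad
\varepsilon\in\{0,1\}^{S_i},$$
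belong to $G$. They form a family $T_i$ with $N_i=2^{|S_i|}$ members.
Put $m_i=\lfloor N_i/4\rfloor$.
By Lemma~\ref{Lcount}, it suffices to find an exposed element in a nonempty
finite set $E\subset G$.

Choose $w\in E$ with $n=\delta(w)$ maximal. Then $n\in\Z$, and $E$ lies in the
subspace $U=\{v\mid\delta(v)\le n\}$. There are $z_1,z_2,z_3\in Z$ with
$$\delta(z_1w)=n+1,\qquad\delta(z_2z_1w)=n+2,\qquad\delta(z_3z_2z_1w)=n+3.$$
By symmetry, assume that $z_1\in X$. Since $z_3z_2z_1\ne0$, we get $z_2\in Y$
and $z_3\in X$. So $s'=z_1$ and $s''=z_3z_2z_1$ belong to $S_1$.
The values of $\delta$ show that $s'w$ and $s''w$ are linearly independent
modulo $U$.

Fix a member $t_\eta$ of $T_1$. For any other member we have
$$t_\varepsilon t_\eta^{-1}w=w+\sum_{s\in S_1}(\varepsilon_s-\eta_s)\,sw .$$
If all coordinates of $\varepsilon$ other than $\varepsilon_{s'}$ and
$\varepsilon_{s''}$ are fixed, then at most one of the four choices of these two
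coordinates gives an element of $U$. Hence $n_1(E,t_\eta^{-1}w)\le N_1/4$,
and $w$ is exposed in direction~$1$.
\end{proof}

Elements of square zero play a similar role in the study of group identities on
units; see for example~\cite{GSV}.

\begin{Theorem}\label{Tnil}
A nil ring $R$ is locally nilpotent if and only if its adjoint group is amenable.
\end{Theorem}
\begin{proof}
If $R$ is locally nilpotent, then so is $1+R$, and this group is amenable.
Suppose that $R$ is not locally nilpotent. Passing to a factor ring, we may
assume that $R\ne0$ has no nonzero locally nilpotent one-sided ideals.

A) We construct finite sets $X,Y\subset R$ with $XX=YY=0$ that generate a
non-nilpotent ring.
Choose $a\ne0$ with $a^2=0$. Then $aRa\ne0$, since otherwise the right ideal
$\Z a+aR$ has square zero. Take $x\in R$ with $axa\ne0$, let $j$ be the largest
integer with $ax^ja\ne0$, and put $y=x^j$, $c=aya$, $u=1+y$.
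Since $ay^ka=0$ for $k\ge2$, we have
\begin{equation}\label{aua}
aua=c\ne0,\qquad au^{-1}a=-c.
\end{equation}
The left ideal $Rc$ is nonzero, since otherwise $\Z c$ is a left ideal of square
zero. Hence the left ideal $(Rc)^2$ is nonzero, and it is not locally nilpotent.
So there are finitely many elements $q_k=r_kcs_kc$, with $r_k,s_k\in R$,
that have arbitrarily long nonzero products. Put
$$x_k=ar_ka,\qquad y_k=uas_kau^{-1},\qquad X=\{x_k\},\qquad Y=\{y_k\}.$$
Clearly $XX=YY=0$. By~\eqref{aua}, $x_ky_ka=-aq_k$, and therefore
$$x_{k_1}y_{k_1}\cdots x_{k_n}y_{k_n}a=(-1)^n a\,q_{k_1}\cdots q_{k_n}.$$
Each $q_k$ ends with the factor $a$. So the right hand side is nonzero whenever
$q_{k_0}q_{k_1}\cdots q_{k_n}\ne0$ for some $k_0$.
Thus the subring $C$ generated by $X\cup Y$ is not nilpotent.

B) We pass to an algebra over a field.
Each power $C^n$ is finitely generated as an ideal. By Zorn's lemma, there is an
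ideal $P$ of $C$ maximal among those containing no power of $C$.
Every nonzero ideal of $\bar C=C/P$ contains a power of $\bar C$,
so $\bar C$ is prime. Hence $\bar C$ is either annihilated by a prime $p$ or
torsion-free. Put $K=\F_p$ or $K=\Q$, respectively.
Then $\bar C$ embeds in the algebra $K\otimes_\Z\bar C$, whose elements are
scalar multiples of elements of $\bar C$. This algebra is nil and not nilpotent,
so it is infinite dimensional.

Apply Lemma~\ref{Lpair} to the images of $X$ and $Y$ in its unital hull.
We obtain a non-amenable subgroup of $1+\bar C$.
Hence $1+C$ and $1+R$ are non-amenable.
\end{proof}

\section{Groups of units of algebraic algebras}\label{Salg}

In this section we describe all algebraic algebras whose group of units is
amenable.

\begin{Theorem}\label{Talg}
Let $A$ be a unital algebra with amenable $A^\times$.
Suppose that either $A$ is algebraic, or $K$ is infinite and $A$ is generated by
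algebraic elements. Then $A$ is locally finite.
\end{Theorem}
\begin{proof}
Let $K$ be infinite. For an algebraic element $x$, the element $1-\lambda x$ is
invertible for all but finitely many $\lambda\in K$.
By Corollary~\ref{Cresolvent}, every finite set of algebraic elements generates
a finite dimensional subalgebra, and the claim follows.

Now let $K$ be finite and $A$ algebraic. Units lift modulo any ideal of $A$.
Indeed, if the image $\bar x$ of $x$ is a unit, then it is a unit of
$K[\bar x]$, and the surjection $K[x]\to K[\bar x]$ of finite commutative rings
is surjective on units. So, arguing by contradiction, we may assume that
$A\ne0$ has no nonzero locally finite one-sided ideals. There are three cases.

a) Some idempotent $e$ is not central. Put $f=1-e$.
Interchanging $e$ and $f$ if necessary, we have $eAf\ne0$.
The right ideal $eAfA$ is not locally finite, so finitely many elements
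$q_k=er_kfs_k$ generate an infinite dimensional algebra.
Put $x_k=er_kf$ and $y_k=fs_ke$. Then
$$q_{k_1}\cdots q_{k_n}q_l=x_{k_1}y_{k_1}\cdots x_{k_n}y_{k_n}\,q_l .$$
Hence the sets $X=\{x_k\}$ and $Y=\{y_k\}$ generate an infinite dimensional
algebra. Since $XX=YY=0$, Lemma~\ref{Lpair} gives a contradiction.

b) All idempotents are central, and $a^2=0$ for some $a\ne0$.
An idempotent $e=ax\in aA$ satisfies $e=axe=aex=a^2x^2=0$.
In an algebraic algebra, a non-nilpotent element $b$ has a nonzero idempotent in
$\Alg(b)$. Hence the nonzero right ideal $aA$ is nil.
It is not locally finite, so it is not locally nilpotent.
By Theorem~\ref{Tnil}, the subgroup $1+aA$ is non-amenable, a contradiction.

c) There are no nonzero nilpotent elements. Then each $K[x]$ is a finite product
of finite fields, so $x^n=x$ for some $n>1$ depending on $x$.
By the commutativity theorem of Jacobson~\cite[Chapter X]{Jac},
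$A$ is commutative. Hence it is locally finite, a contradiction.
\end{proof}

For instance, if $K$ is infinite and the group algebra of a periodic group has
an amenable group of units, then the periodic group is locally finite.

\begin{Corollary}\label{Calg}
Let $A$ be a unital algebraic algebra. Then $A^\times$ is amenable if and only if
$A$ is locally finite and at least one of the following holds:
\begin{enumerate}
\item $K$ is algebraic over a finite field;
\item $A/\Rad A$ is commutative.
\end{enumerate}
\end{Corollary}
\begin{proof}
Let $A$ be locally finite. In case (i) the group $A^\times$ is locally finite.
In case (ii) it is an extension of the locally nilpotent group $1+\Rad A$ by an
abelian group. In both cases it is amenable.

Conversely, let $A^\times$ be amenable. By Theorem~\ref{Talg}, $A$ is locally
finite. Suppose that (i) fails. Then the group of units of every noncommutative
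finite dimensional simple $K$-algebra contains a nonabelian free subgroup.
This is classical for $\GL_2(K)$, and for division algebras it is a consequence
of the Tits alternative~\cite{Gon}.
Hence $B/\Rad B$ is commutative for each finite dimensional unital subalgebra
$B\subset A$. It follows that the ideal of $A$ generated by all commutators
$xy-yx$ is nil, so it lies in $\Rad A$.
\end{proof}

\section{Golod groups, Lie and Jordan algebras, Engel elements}\label{Sappl}

In this section we return to the objects discussed in the Introduction.

\begin{Corollary}\label{CGolod}
Let $R=\Alg(x_1,\dots,x_r)$ be an infinite dimensional nil algebra, and let
$x_i^{d_i}=0$. Put $D=\sum_i(d_i-1)$.
\begin{enumerate}
\item If $\ch K=0$ or $\ch K>D$, then the Golod group is non-amenable.
\item If $\Lambda\subset K$ has $D+1$ elements, then the elements
$1+\lambda x_i$, $\lambda\in\Lambda$, generate a non-amenable group.
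\item Over any field, $1+R$ has a finitely generated non-amenable subgroup.
\end{enumerate}
\end{Corollary}
\begin{proof}
Use Theorems~\ref{Tzero} and~\ref{Tp} for (i), Corollary~\ref{Cresolvent}
for (ii), and Theorem~\ref{Tnil} for (iii).
\end{proof}

Applied to the graded algebras of~\cite{Zheng,Gubarev} in characteristic $p$,
this gives finitely generated residually finite non-amenable $p$-groups whose
linear span has Gelfand--Kirillov dimension at most two.
Note also that (ii) uses nothing beyond Section~\ref{Sineq}.
Together with the theorem of Golod over an infinite field of characteristic $p$,
it is a short proof that non-amenable periodic groups exist.

\begin{Corollary}
Let $v_0,v_1,v_2$ be the generators of the fractal associative superalgebra
$\mathbf A$ of~\cite{PeSh}. If $\ch K=0$ or $\ch K\ge11$, then the group
$\langle1+v_0,1+v_1,1+v_2\rangle$ is non-amenable.
\end{Corollary}
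\begin{proof}
By~\cite[Section 4]{PeSh}, $\mathbf A$ is infinite dimensional and
$v_i^2=x_{i+1}v_{i+3}$, where the Grassmann variable $x_{i+1}$ anticommutes with
$v_{i+3}$. Hence $v_i^4=0$. Apply Theorems~\ref{Tzero} and~\ref{Tp} with
$\sum_i(d_i-1)=9$.
\end{proof}

Next we give the analogue of Theorem~\ref{TMZ} announced above.

\begin{Corollary}
Let $\ch K=0$.
\begin{enumerate}
\item Let a Lie algebra $L$ be generated by $\ad$-nilpotent elements
$x_1,\dots,x_r$. Then $L$ is nilpotent if and only if the automorphisms
$\exp(\ad x_i)$ generate an amenable group.
\item Let a nil Jordan algebra $J$ be generated by $x_1,\dots,x_r$, and let
$R_z$ denote multiplication by $z$. Then $J$ is nilpotent if and only if the
operators $\exp R_z$, $z\in\{x_i,\,x_ix_j\}$, generate an amenable group.
\end{enumerate}
\end{Corollary}
\begin{proof}
In both cases the operators under the exponential sign are nilpotent and
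generate the multiplication algebra; for Jordan algebras
see~\cite[Chapters 3, 4]{ZSSS}.
For a nilpotent operator $a$ we have $\Alg(\exp a-1)=\Alg(a)$.
By Theorem~\ref{Tzero}, the group is amenable exactly when the multiplication
algebra is nilpotent, that is, when the algebra itself is nilpotent.
\end{proof}

An element $g$ of a group is a \emph{bounded left Engel element} if some iterate
of the map $y\mapsto y^{-1}g^{-1}yg$ sends the whole group to $1$.

\begin{Corollary}\label{CEngel}
Let $G$ be a residually torsion-free nilpotent group generated by finitely many
bounded left Engel elements. Then $G$ is either nilpotent or non-amenable.
\end{Corollary}
\begin{proof}
Let $g$ be one of the generators, and suppose that the $n$th iterate of its map
is trivial. Let $Q$ be a torsion-free nilpotent factor group of $G$, and let
$L_Q$ be its Malcev Lie algebra over $\Q$.
The polynomial map $Y\mapsto\log(e^{-Y}g^{-1}e^Yg)$ of $L_Q$ fixes $0$ and has
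differential $\Ad g^{-1}-1$ there. Its $n$th iterate vanishes on the Zariski
dense set $\log Q$, hence everywhere. So $(\Ad g^{-1}-1)^n=0$ on $L_Q$,
with $n$ independent of $Q$.

Thus the generators act on $\bigoplus_Q L_Q$ by unipotent operators.
If $G$ is amenable, the image of this action is nilpotent by
Theorem~\ref{Tzero}. An element of the kernel is central in every $Q$,
hence central in $G$. Therefore $G$ is nilpotent.
\end{proof}

\begin{Remark}
The Engel condition is used in an essential way, and the amenable group
$\Z\wr\Z$ shows that it cannot be omitted.
Our method does not decide whether a residually torsion-free nilpotent group can
have intermediate growth.
\end{Remark}

\end{document}
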